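# The Newton height determines the $L^2$ decay of $(2+1)$-dimensional oscillatory integral operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp $L^2$ decay exponent of a $(2+1)$-dimensional oscillatory integral operator with an arbitrary real-analytic phase. It equals $1/(2h)$, where $h$ is the Newton height of the phase. For homogeneous phases this proves a conjecture of Greenleaf, Pramanik and Tang in dimension $2+1$. The main step holds in every dimension $n+1$: up to logarithms, the norm is attained on a single wave packet. We also remove both logarithmic losses from the theorem of Cho, Lee and Yang on binomial phases.

## 1. Introduction

Let $S$ be real-valued and real-analytic near the origin of $\mathbb R^n\times\mathbb R$, and let $a\in C_c^\infty(\mathbb R^{n+1})$. We study the $L^2(\mathbb R)\to L^2(\mathbb R^n)$ norm of
$$T_\lambda f(x)=\int_{\mathbb R} e^{i\lambda S(x,t)}a(x,t)f(t)\,dt$$
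for large $\lambda$. Terms depending only on $x$ or only on $t$ do not affect the norm, so we assume
$$S(x,t)=\sum_{j\ge1}S_j(x)t^j,\qquad S_j(0)=0,\qquad S\not\equiv0 .$$

The *Newton polyhedron* of a nonzero power series $G$ in $m$ variables is the convex hull of the sets $\gamma+[0,\infty)^m$, where $\gamma$ runs over the exponents occurring in $G$. The *Newton distance* $d(G)$ is the least $u$ such that $(u,\dots,u)$ lies in this polyhedron. For a real-analytic local diffeomorphism $\phi$ of $\mathbb R^n$ fixing $0$, put $S_\phi(y,t)=S(\phi(y),t)$. Define the *Newton height* and the *modified Newton distance* by
$$h(S)=\sup_{\phi}d(S_\phi),\qquad \delta_{\rm mod}(S)=\sup_{\phi\ \rm linear}d(S_\phi).$$

### Previous results

For $n=1$, Phong and Stein [PS] proved the sharp bound $\|T_\lambda\|\lesssim\lambda^{-1/(2d(S))}$ for all analytic phases. Greenleaf, Pramanik and Tang [GPT] conjectured that for homogeneous polynomial phases in higher dimensions the decay is $\lambda^{-1/(2\delta_{\rm mod})}$, up to a power of $\log\lambda$. For $n=2$, the best results we know of concern three special classes.

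* **Homogeneous polynomials whose first and last nonzero coefficients $S_j$ have no repeated factors.** Lang and Tang [LT], extending Tang [Ta], proved the conjecture for these. Their bound has no logarithm when $\delta_{\rm mod}>1$.
* **Products $P(x)t^k$.** Xu [Xu] obtained the sharp exponent $\frac12\min(1/h_P,1/k)$, where $h_P$ is Varchenko's height of $P$.
* **Binomials $x_1^{k-k_P}t^{k_P}+x_2^{k-k_Q}t^{k_Q}$ with $1\le k_P<k_Q<k$.** Cho, Lee and Yang [CLY], extending the cubic case [TX], proved $\lambda^{-\rho_*}\lesssim\|T_\lambda\|\lesssim\lambda^{-\rho_*}(\log\lambda)^\gamma$ when $a(0)\ne0$. Here
$$2\rho_*=\min\Big\{\frac1{k-k_P}+\frac1{k-k_Q},\ \ \frac1{k-k_P}+\frac1{k_Q}\Big(1-\frac{k_P}{k-k_P}\Big),\ \ \frac1{k_P}\Big\},\tag{1.1}$$
and $\gamma=0$ except in two critical families, where $\gamma=1$.

### New results

Our main theorem needs no homogeneity, product structure or nondegeneracy.

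**Theorem A.** *Let $n=2$ and let $S$ be any real-analytic phase. Then $h=h(S)$ is rational, and the supremum defining it is attained. If $a$ is supported sufficiently near the origin, then*
$$\|T_\lambda\|\le C\lambda^{-1/(2h)}(\log\lambda)^{7/4}.$$
*If $a(0)\neq0$, then $\|T_\lambda\|\ge c\lambda^{-1/(2h)}$.*

**Corollary B.** *If $S$ is a homogeneous polynomial, then $h(S)=\delta_{\rm mod}(S)$. Hence the Greenleaf–Pramanik–Tang conjecture holds in dimension $2+1$.*

Theorem A rests on a uniform estimate valid for every $n$. Let $Q=[-\frac12,\frac12]^n$ and $I_0=[-\frac12,\frac12]$. For continuous $P:Q\times I_0\to\mathbb R$, let $T_P:L^2(I_0)\to L^2(Q)$ be the operator with kernel $e^{iP(x,t)}$. Write $\operatorname{osc}_I g=\sup_Ig-\inf_Ig$, and set
$$W(P)=\sup_{x_0\in Q,\ I\subset I_0}|I|\cdot\big|\{x\in Q:\ \operatorname{osc}_I\big(P(x,\cdot)-P(x_0,\cdot)\big)\le1\}\big| ,$$
where $I$ runs over compact intervals. Then $0<W(P)\le1$.

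**Theorem C.** *Let $(P_\omega)$ be a family of continuous phases such that $(\omega,x,t)\mapsto P_\omega(x,t)$ is globally subanalytic. There is a constant $C$, depending only on the family, such that every member $P$ satisfies*
$$\cos^2(\tfrac12)\,W(P)\le\|T_P\|^2\le C\,W(P)\Big(\log\frac e{W(P)}\Big)^{5/2}.$$
*In particular, this holds for all real polynomials $P$, with $C$ depending only on $n$ and the degree.*

**Theorem D.** *For every $n$ and every real-analytic $S$ there is a rational number $\sigma=\sigma(S)\le1/h(S)$ with the following properties. If $a$ is supported sufficiently near the origin, then*
$$\|T_\lambda\|\le C\lambda^{-\sigma/2}(\log\lambda)^{(2n+3)/4}.$$
*If $a(0)\ne0$, then $\|T_\lambda\|\ge c\lambda^{-\sigma/2}$. The number $\sigma$ is given by the sublevel set formula (4.5) below.*

Finally, we give two classes with no logarithmic loss. Write $\sigma(S,z)$ for the exponent of Theorem D with the origin moved to $z$.

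**Theorem E.** *In each case below, $\|T_\lambda\|\le C\lambda^{-\Theta/2}$ for every amplitude, and $\|T_\lambda\|\ge c\lambda^{-\Theta/2}$ if $a(0)\ne0$.*

*(a) $S=\sum_{j=1}^n\pm x_j^{p_j}t^{q_j}$ with positive integers $p_j,q_j$, and*
$$\Theta:=\max\Big\{\sum_j\theta_j:\ 0\le\theta_j\le1/p_j,\ \sum_jq_j\theta_j\le1\Big\}<1 .$$
*This includes every phase of [CLY], with $\Theta=2\rho_*$. Thus their theorem holds with $\gamma=0$ in all cases.*

*(b) $S$ is a polynomial with $S(u^{w_1}x_1,\dots,u^{w_n}x_n,u^{w_{n+1}}t)=uS(x,t)$ for $u>0$, where all $w_i>0$, and $\sigma(S,z)>\Theta:=\sum_i w_i$ for every $z\neq0$.*

We do not claim that the powers of the logarithm in Theorems A, C and D are optimal. The papers above obtain smaller powers for their special classes. Section 7 shows that some logarithm is necessary in each of these theorems, and that the formula $\sigma=1/h$ fails for $n=3$.

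### Method

We start from the stationary set method of Basu, Guo, Zhang and Zorin-Kranich [BGZZ], which bounds a scalar oscillatory integral using o-minimality. Bounding only the absolute value of the kernel of $T^*T$ can lose a power of $\lambda$. We therefore use their idea to obtain an exact formula, which writes $T^*T$ as an average of $(1+1)$-dimensional oscillatory operators with tame phases. These are estimated on regions with monotone boundaries, in the spirit of [CCW, PSS2]. For $n=2$, theorems of Varchenko and Karpushkin then identify the exponent of $W$.

## 2. Facts from o-minimality

The globally subanalytic sets are those definable in the structure $\mathbb R_{\rm an}$. They include semialgebraic sets and graphs of analytic functions restricted to compact boxes. By *definable* we mean definable in the larger o-minimal structure $\mathbb R_{\rm an,exp}$ [DMM]. Both classes are closed under first-order definitions, in particular under suprema and derivatives. A *definable family* is one that is jointly definable in its variables and its real parameters.

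We use the following standard facts. See [DM] for (O1), (O2) and (O5).

**(O1)** In a definable family of subsets of $\mathbb R$, each set is a union of a bounded number of points and intervals. In a definable family of functions of one variable, each domain splits into a bounded number of points and intervals on which the function is continuous and weakly monotone.

**(O2)** Definable sets and functions admit $C^2$ cell decompositions compatible with any finite collection of definable sets. The fibres of a cell over its initial coordinates are cells.

**(O3)** [CLR] For a globally subanalytic family of subsets $E_\omega\subset Q$, the function $\omega\mapsto|E_\omega|$ is definable.

**(O4)** [Mi, Proposition 5.2] Let $g(r,\lambda)>0$ be globally subanalytic. There is a finite set $R\subset\mathbb Q$ such that, for each $r$, we have $g(r,\lambda)\sim c\lambda^{q}$ as $\lambda\to\infty$, for some $c>0$ and $q\in R$.

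**(O5)** A globally subanalytic family of nonempty sets has a globally subanalytic choice function.

## 3. Proof of Theorem C

Write $W=W(P)$ and $L=\log(e/W)\ge1$. Constants in this section depend only on the definable families involved, never on their parameters.

For the lower bound, take $f=e^{-iP(x_0,\cdot)}\mathbf 1_I$. For $x$ in the set appearing in the definition of $W$, we have $|T_Pf(x)|\ge\cos(\frac12)|I|$. Since $\|f\|_2^2=|I|$, the lower bound follows.

The upper bound needs three lemmas.

**Lemma 1.** *Let $g$ belong to a definable family of $C^2$ functions on bounded open intervals $J$. Let $\ell$ be the supremum of the lengths of compact subintervals of $J$ on which $g$ has oscillation at most $1$. Then $|\int_Je^{ig}|\lesssim\ell$.*

*Proof.* By (O1), split $J$ into boundedly many intervals on which $g'$ is monotone and does not change sign. In each of them, $\{|g'|\le1/(2\ell)\}$ is an interval. Its length is at most $2\ell$, since otherwise $g$ would have oscillation at most $1$ on a compact interval of length $2\ell$. The remaining interval contributes $O(\ell)$ by van der Corput's first derivative test. ∎

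Let $\psi:D\to\mathbb R$ with $D\subset I_0^2$. Call a compact rectangle $I\times J\subset D$ *flat* if
$$|\psi(t,s)-\psi(t',s)-\psi(t,s')+\psi(t',s')|\le1\qquad(t,t'\in I,\ s,s'\in J).$$

**Lemma 2.** *Let $(D,\psi)$ belong to a definable family. Suppose that every flat rectangle has area at most $A$, where $A>0$. Then the operator $U$ with kernel $e^{i\psi}\mathbf 1_D$ satisfies*
$$\|U\|^2\lesssim A\log(e+1/A).$$

*Proof.* Apply (O2), with the parameters as initial coordinates. Up to a null set, $D$ is a disjoint union of boundedly many open cells
$$\{(t,s):\ t_1<t<t_2,\ g_1(t)<s<g_2(t)\}$$
on each of which $\psi$ is $C^2$ and $\psi_{ts}$ does not change sign. By (O1) we may subdivide $(t_1,t_2)$ so that $g_1$ and $g_2$ are monotone. It suffices to treat one such cell, which we again call $D$. All its horizontal and vertical sections are intervals.

Put $D_t=\{s:(t,s)\in D\}$. The kernel of $UU^*$ is
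$$H(t,t')=\int_{D_t\cap D_{t'}}e^{ig(s)}\,ds,\qquad g(s)=\psi(t,s)-\psi(t',s).$$
Let $t<t'$, and suppose $\operatorname{osc}_Jg\le1$ for some $J=[s_1,s_2]\subset D_t\cap D_{t'}$. Since the sections of $D$ are intervals, $[t,t']\times J\subset D$. Since $\psi_{ts}$ does not change sign,
$$\iint_{[t,t']\times J}|\psi_{ts}|=|g(s_2)-g(s_1)|\le1 .$$
So this rectangle is flat, and $|J|\le A/|t-t'|$. Lemma 1 gives $|H(t,t')|\lesssim\min(1,A/|t-t'|)$. Schur's test completes the proof. ∎

For a compact interval $I\subset I_0$, a function $\alpha:I\to\mathbb R$ and $k\in\mathbb Z$, put
$$\mu_k^{I,\alpha}(x)=\big|\{t\in I:\ k/2\le P(x,t)-\alpha(t)<(k+1)/2\}\big| .$$

**Lemma 3.** *If $\alpha$ belongs to a definable family, then*
$$\int_Q\sum_k\mu_k^{I,\alpha}(x)^2\,dx\lesssim|I|\,WL .$$

*Proof.* Let $\mathcal D$ be the collection of closed intervals obtained from $I$ by repeated bisection. For $I'\in\mathcal D$, put
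$$E(I')=\{x\in Q:\ \operatorname{osc}_{I'}(P(x,\cdot)-\alpha)\le\tfrac12\}.$$
If $x,x_0\in E(I')$, then $\operatorname{osc}_{I'}(P(x,\cdot)-P(x_0,\cdot))\le1$. Hence
$$|I'|\,|E(I')|\le\min(W,|I'|).$$

By (O1), the set defining $\mu_k^{I,\alpha}(x)$ has boundedly many components. If it has positive measure, it therefore contains some $I'\in\mathcal D$ with $|I'|\gtrsim\mu_k^{I,\alpha}(x)$, and then $x\in E(I')$. For fixed $x$, different $k$ give disjoint intervals $I'$. Thus
$$\int_Q\sum_k\mu_k^{I,\alpha}(x)^2\,dx\lesssim\sum_{I'\in\mathcal D}|I'|^2|E(I')|\le|I|\sum_{j\ge0}\min(W,2^{-j})\lesssim|I|\,WL.\qquad∎$$

We now prove the upper bound.

**Step 1: an exact formula for $T_P^*T_P$.** The kernel of $T_P^*T_P$ is
$$K(t,s)=\int_Qe^{i(P(x,s)-P(x,t))}\,dx .$$
Put
$$m(t,s,u)=\big|\{x\in Q:\ |P(x,s)-P(x,t)-u|\le1\}\big|\in[0,1].$$
By Fubini's theorem and the layer cake formula,
$$2\sin(1)\,K(t,s)=\int_{\mathbb R}e^{iu}m(t,s,u)\,du=\int_0^1\int_{\{u:\ m(t,s,u)\ge\tau\}}e^{iu}\,du\,d\tau .\tag{3.1}$$

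As a function of $u$, $m$ is upper semicontinuous and compactly supported. By (O3), it is definable jointly in $(\omega,t,s,u)$. So for $\tau>0$ the set $\{u:m(t,s,u)\ge\tau\}$ is a union of at most $N$ disjoint compact intervals, possibly degenerate, where $N$ depends only on the family.

List these intervals in increasing order as $[\psi_{1,\tau},\psi_{2,\tau}]$, $[\psi_{3,\tau},\psi_{4,\tau}]$, and so on. Let $D_{\nu,\tau}$ be the set of $(t,s)$ for which $\psi_{\nu,\tau}(t,s)$ exists. The pairs $(D_{\nu,\tau},\psi_{\nu,\tau})$ form definable families with parameters $(\omega,\tau)$, and
$$m\big(t,s,\psi_{\nu,\tau}(t,s)\big)\ge\tau\quad\text{on }D_{\nu,\tau}.\tag{3.2}$$
Let $U_{\nu,\tau}$ have kernel $e^{i\psi_{\nu,\tau}}\mathbf 1_{D_{\nu,\tau}}$. Evaluating the inner integral in (3.1) gives
$$T_P^*T_P=\frac1{2i\sin1}\sum_{\nu=1}^{2N}(-1)^\nu\int_0^1U_{\nu,\tau}\,d\tau.\tag{3.3}$$

**Step 2: flat rectangles are small.** Let $I\times J$ be a flat rectangle of positive area for $\psi=\psi_{\nu,\tau}$. Fix $(t_0,s_0)\in I\times J$, and put
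$$\alpha(t)=\psi(t_0,s_0)-\psi(t,s_0),\qquad\beta(s)=\psi(t_0,s).$$
These functions belong to fixed definable families. Flatness gives $|\psi(t,s)-\beta(s)+\alpha(t)|\le1$ on $I\times J$. By (3.2), for every $(t,s)\in I\times J$,
$$\big|\{x\in Q:\ |(P(x,s)-\beta(s))-(P(x,t)-\alpha(t))|\le2\}\big|\ge\tau .$$
Integrate over $I\times J$, and then use Fubini, Cauchy–Schwarz and Lemma 3:
$$\tau|I||J|\le\int_Q\sum_{|k-l|\le5}\mu_k^{I,\alpha}(x)\,\mu_l^{J,\beta}(x)\,dx\lesssim(|I||J|)^{1/2}\,WL .$$
Hence every flat rectangle has area at most $A=(C_1WL/\tau)^2$, for a constant $C_1\ge1$.

**Step 3: conclusion.** Since $A\ge W^2$, we have $\log(e+1/A)\lesssim L$. Lemma 2 gives $\|U_{\nu,\tau}\|\lesssim WL^{3/2}/\tau$. Trivially, $\|U_{\nu,\tau}\|\le1$ as well. By (3.3),
$$\|T_P\|^2\lesssim W+\int_W^1\frac{WL^{3/2}}{\tau}\,d\tau\lesssim WL^{5/2}.\qquad∎$$

## 4. Proof of Theorem D

Put $Q_r=rQ$ and $B_r=rQ\times rI_0$. Fix $r_0\le1$ such that $S$ is analytic near $B_{r_0}$, and let $0<r\le r_0$. Constants may now depend on $r$, but not on $\lambda$.

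**Removing the amplitude.** Let $T_{\lambda,r}$ have kernel $e^{i\lambda S}\mathbf 1_{B_r}$. By Fourier inversion, any $b\in C_c^\infty(\mathbb R^{n+1})$ is an absolutely convergent superposition of the products $e^{ix\cdot\xi}e^{it\eta}$. So multiplying a kernel by $b$ increases the operator norm by at most a factor $C_b$. Taking $b=a$, or $b=1/a$ near $B_r$, we get
$$\begin{aligned}\|T_\lambda\|&\lesssim\|T_{\lambda,r}\|&&\text{if }\operatorname{supp}a\subset B_r,\\ \|T_{\lambda,r}\|&\lesssim\|T_\lambda\|&&\text{if }a\text{ has no zero in }B_r.\end{aligned}\tag{4.1}$$

For $x_0\in Q_r$ and a compact interval $I\subset rI_0$, put
$$E(r,\lambda,x_0,I)=\{x\in Q_r:\ \operatorname{osc}_I(S(x,\cdot)-S(x_0,\cdot))\le1/\lambda\},$$
$$W_r(\lambda)=\sup_{x_0,I}|I|\,|E(r,\lambda,x_0,I)| .$$
If $|I|=c/\lambda$ with $c$ small, then $E=Q_r$. So $W_r(\lambda)\gtrsim1/\lambda$. Theorem C, applied to the family $\lambda S(rx,rt)$, now gives
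$$W_r(\lambda)\lesssim\|T_{\lambda,r}\|^2\lesssim W_r(\lambda)(\log\lambda)^{5/2}.\tag{4.2}$$

**A subanalytic substitute for volume.** For a globally subanalytic set $E\subset[-\frac12,\frac12]^n$ with sections $E_{x_1}$, define recursively
$$v_1(E)=|E|,\qquad v_n(E)=\sup_{0<u\le1}u\,\big|\{x_1:\ v_{n-1}(E_{x_1})\ge u\}\big| .$$
By (O1), the measure of a subset of $\mathbb R$ in a globally subanalytic family is a sum of boundedly many differences of endpoints. By induction, $v_n(E_\omega)$ is therefore globally subanalytic in $\omega$ whenever the family $(E_\omega)$ is.

For $0<\varepsilon<1/e$ we claim that
$$v_n(E)\le|E|\le C_n\,(v_n(E)+\varepsilon)\log^{n-1}(1/\varepsilon).\tag{4.3}$$
Both inequalities follow by induction on $n$. The first uses Chebyshev's inequality. The second uses
$$\int v_{n-1}(E_{x_1})\,dx_1\le\int_0^1\min\big(1,v_n(E)/u\big)\,du\le\varepsilon+v_n(E)\log(1/\varepsilon).$$

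**The exponent.** Define $W_r^*(\lambda)$ like $W_r(\lambda)$, with $v_n(E)$ in place of $|E|$. It is globally subanalytic in $(r,\lambda)$. Since $v_n(Q_r)=r^n$, we also have $W_r^*(\lambda)\gtrsim1/\lambda$. By (O4),
$$W_r^*(\lambda)\sim c(r)\lambda^{-\sigma(r)},$$
where $\sigma(r)\in[0,1]$ takes finitely many values, all rational. Taking $\varepsilon=1/\lambda$ in (4.3) gives
$$\lambda^{-\sigma(r)}\lesssim W_r(\lambda)\lesssim\lambda^{-\sigma(r)}(\log\lambda)^{n-1}.\tag{4.4}$$
Since $W_r$ is monotone in $r$, so is $\sigma(r)$. Hence $\sigma(r)$ equals a constant $\sigma$ for all small $r$:
$$\sigma=\lim_{\lambda\to\infty}\frac{\log(1/W_r(\lambda))}{\log\lambda}\qquad\text{for all sufficiently small }r.\tag{4.5}$$
Together, (4.1), (4.2) and (4.4) give both norm estimates in Theorem D.

**The inequality $\sigma\le1/h$.** For $w\in[0,\infty)^m$, put $|w|=\sum w_i$. Let $\operatorname{ord}_wG$ be the minimum of $w\cdot\gamma$ over the exponents $\gamma$ occurring in $G$, with $\operatorname{ord}_w0=\infty$. If $G\not\equiv0$ and $G(0)=0$, the supporting hyperplane theorem gives
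$$1/d(G)=\min\{|w|:\ w\in[0,\infty)^m,\ \operatorname{ord}_wG\ge1\}.\tag{4.6}$$

Given $\phi$, choose a minimizing $w$ for $G=S_\phi$. For small $c$, absolute convergence of the Taylor series gives $|S_\phi|\le1/(2\lambda)$ on the box
$$|y_i|\le c\lambda^{-w_i}\quad(1\le i\le n),\qquad|t|\le c\lambda^{-w_{n+1}}.$$
Taking $x_0=0$, we obtain $W_r(\lambda)\gtrsim\lambda^{-|w|}$. Therefore
$$\sigma\le1/d(S_\phi)\quad\text{for every }\phi.\tag{4.7}$$
This completes the proof. ∎

## 5. Proofs of Theorem A and Corollary B

We use the following known result on functions of two variables. It combines Varchenko's theorem on adapted coordinates [Va] with Karpushkin's stability theorem [Ka]. See also [PSS1], and [Gr] for the formulation in terms of sublevel sets.

**Theorem (Varchenko, Karpushkin).** *Let $F(x,z)$ be real-analytic near $(0,0)\in\mathbb R^2\times\mathbb R^m$. Suppose that $F_0=F(\cdot,0)\not\equiv0$, $F_0(0)=0$ and $\nabla F_0(0)=0$. Then there is a real-analytic local diffeomorphism $\phi$ fixing $0$ such that the following holds with $D=d(F_0\circ\phi)$. For each $\eta>0$ there are a constant $C$ and neighbourhoods $U\subset\mathbb R^2$, $V\subset\mathbb R^m$ of the origin with*
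$$|\{x\in U:\ |F(x,z)|\le\varepsilon\}|\le C\varepsilon^{1/D-\eta}\qquad(z\in V,\ 0<\varepsilon<1).\tag{5.1}$$

**Proof of Theorem A.** By Theorem D and (4.7), it suffices to find one $\phi$ with $1/d(S_\phi)\le\sigma$.

*Step 1: the length of an extremal wave packet.* By (O5), choose $x_0$ and $I=[t_0,t_0+\delta]$ as globally subanalytic functions of $(r,\lambda)$ so that $E=E(r,\lambda,x_0,I)$ satisfies $\delta\,v_2(E)\ge\frac12W_r^*(\lambda)$.

By (O4), $\delta\sim c'(r)\lambda^{-\kappa(r)}$, where $\kappa(r)$ takes finitely many values, all rational. Fix a value $\kappa$ taken along a sequence $r\to0$. From now on, $r$ belongs to this sequence and is small enough that $\sigma(r)=\sigma$. Since $\lambda^{-\sigma}\lesssim\delta\le1$, we have $0\le\kappa\le\sigma$. By (4.3),
$$|E|\gtrsim\lambda^{\kappa-\sigma}.\tag{5.2}$$

*Step 2: reduction to finitely many coefficients.* If $\kappa>0$, let $\mathcal J=\{j\ge1:j\kappa<1\}$. If $\kappa=0$, let $\mathcal J$ be a finite set such that the $S_j$ with $j\in\mathcal J$ generate the same ideal as all the $S_j$. Such a set exists because the ring of convergent power series is Noetherian.

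Suppose that $\phi$ and $w\in[0,\infty)^2$ satisfy
$$\operatorname{ord}_w(S_j\circ\phi)\ge1-j\kappa\qquad(j\in\mathcal J).\tag{5.3}$$
Then the same inequality holds for every $j\ge1$. For $\kappa>0$ this is trivial, and for $\kappa=0$ it follows from ideal membership. Hence $\operatorname{ord}_{(w,\kappa)}S_\phi\ge1$, and (4.6) gives $1/d(S_\phi)\le|w|+\kappa$.

It remains to achieve (5.3) with $|w|\le\sigma-\kappa$. If $S_j\equiv0$ for all $j\in\mathcal J$, then $w=0$ works. So assume otherwise.

*Step 3: an auxiliary function.* For $z=(x_0,t_0)$, put
$$G_j(x,z)=\frac1{j!}\big(\partial_t^jS(x,t_0)-\partial_t^jS(x_0,t_0)\big),$$
so that $G_j(x,0)=S_j(x)$. Since $\kappa$ is rational, there is $N>0$ such that $N_j=N/(1-j\kappa)$ is a positive even integer for every $j\in\mathcal J$. Define
$$F(x,z)=\sum_{j\in\mathcal J}G_j(x,z)^{N_j}.$$
This function satisfies the hypotheses of the Varchenko–Karpushkin theorem. Let $\phi$ and $D$ be as in that theorem. We claim that
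$$N/D\le\sigma-\kappa.\tag{5.4}$$

Fix a small $\eta>0$, and let $U,V$ be as in (5.1). Fix $r$ in our sequence with $Q_r\subset U$ and $B_r\subset V$. Let $z$, $\delta$ and $E$ be as chosen in Step 1. Put $\ell=\lambda^{-\kappa-\eta}$, so that $\ell\le\delta$ for large $\lambda$.

Choose an integer $M\ge\max\mathcal J$ with $(M+1)\eta\ge1$. For $x\in E$ and $0\le u\le1$, Taylor's theorem and the definition of $E$ give
$$\Big|\sum_{j=1}^MG_j(x,z)\,\ell^ju^j\Big|\le\lambda^{-1}+C\ell^{M+1}\lesssim\lambda^{-1}.$$
All norms on polynomials of degree at most $M$ are equivalent, so $|G_j(x,z)|\lesssim\lambda^{-1+j\kappa+j\eta}$. Hence $F(x,z)\lesssim\lambda^{-N+B\eta}$ on $E$, where $B=\max_{j\in\mathcal J}jN_j$.

By (5.2) and (5.1),
$$\lambda^{\kappa-\sigma}\lesssim|E|\lesssim\lambda^{-(N-B\eta)(1/D-\eta)}.$$
Letting $\lambda\to\infty$ gives $\sigma-\kappa\ge(N-B\eta)(1/D-\eta)$. The numbers $\sigma,\kappa,N,B,D$ do not depend on $\eta$. Letting $\eta\to0$ proves (5.4).

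*Step 4: conclusion.* By (4.6), there is $w\in[0,\infty)^2$ with $|w|=N/D$ and $\operatorname{ord}_w(F_0\circ\phi)\ge N$. A sum of squares of nonzero real power series is nonzero. So the terms of least $w$-order in
$$F_0\circ\phi=\sum_{j\in\mathcal J}(S_j\circ\phi)^{N_j}$$
cannot all cancel. Thus
$$\min_{j\in\mathcal J}N_j\operatorname{ord}_w(S_j\circ\phi)=\operatorname{ord}_w(F_0\circ\phi)\ge N .$$
This is (5.3), and $|w|\le\sigma-\kappa$ by (5.4). ∎

**Proof of Corollary B.** Let $A$ be the derivative of $\phi$ at $0$. Each nonzero $S_j$ is homogeneous, so $S_j\circ A$ is the lowest-degree homogeneous part of $S_j\circ\phi$. Every monomial of $S_A$ therefore occurs in $S_\phi$, and $d(S_A)\ge d(S_\phi)$. Hence $h=\delta_{\rm mod}$, for any $n$. Now apply Theorem A. ∎

## 6. Proof of Theorem E

**(a)** As in (4.1), we may replace $a$ by the indicator of a cube $[-R,R]^{n+1}$. The half $t<0$ differs from the half $t>0$ only by the signs in $S$, so we consider $0<t<R$.

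Let $(\theta_j)$ attain the maximum defining $\Theta$. Van der Corput's lemma gives
$$\Big|\int_{-R}^Re^{i\mu x^{p_j}}dx\Big|\lesssim\min(1,|\mu|^{-1/p_j})\le|\mu|^{-\theta_j}.$$
Also, $|t^q-s^q|\ge|t-s|\max(t,s)^{q-1}$ for $t,s>0$. Using $\sum q_j\theta_j\le1$, we see that the kernel of $T_\lambda^*T_\lambda$ satisfies
$$|K(t,s)|\lesssim\prod_j\big(\lambda|t^{q_j}-s^{q_j}|\big)^{-\theta_j}\lesssim\lambda^{-\Theta}|t-s|^{-\Theta}\max(t,s)^{\Theta-1}.$$
The last kernel is symmetric and homogeneous of degree $-1$. Since $\Theta<1$,
$$\int_0^\infty|1-s|^{-\Theta}\max(1,s)^{\Theta-1}s^{-1/2}\,ds<\infty .$$
Schur's test with the weight $s^{-1/2}$ gives $\|T_\lambda\|^2\lesssim\lambda^{-\Theta}$.

For the lower bound, note that $(u,\dots,u)$ lies in the Newton polyhedron of $S$ exactly when there are $\mu_j\ge0$ with $\sum\mu_j=1$, $\mu_jp_j\le u$ and $\sum\mu_jq_j\le u$. Setting $\theta_j=\mu_j/u$ shows that $1/d(S)=\Theta$. So $\sigma\le\Theta$ by (4.7), and Theorem D gives the lower bound.

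For the phases of [CLY], take $(p_1,q_1)=(k-k_P,k_P)$ and $(p_2,q_2)=(k-k_Q,k_Q)$. Given $0\le\theta_1\le\min(1/p_1,1/q_1)$, the largest admissible value of $\theta_1+\theta_2$ is
$$g(\theta_1)=\theta_1+\min\{1/p_2,\ (1-q_1\theta_1)/q_2\}.$$
This function increases on $\mathbb R$ because $q_1<q_2$. Hence $\Theta=\min\{g(1/p_1),g(1/q_1)\}$, which is (1.1). Finally, $\Theta\le1$ always holds. Equality would force $\theta_2=0$ and $\theta_1=1$, because $q_2\ge2$. This is impossible since $p_1\ge2$.

**(b)** Let $\Delta_u$ denote the given dilations. Choose $\chi\in C_c^\infty$ equal to $1$ near $\{0\}\cup\operatorname{supp}a$. For the upper bound we may replace $a$ by $\chi$.

Put $b=\chi-\chi\circ\Delta_2$. Then $\chi=\sum_{j\ge0}b\circ\Delta_{2^j}$ away from $0$, and $b$ is supported in a compact set not containing $0$. By Theorem D and a finite partition of unity, there is $\sigma'>\Theta$ such that the operator with kernel $e^{i\mu S}b$ has norm $O(\min(1,\mu^{-\sigma'/2}))$ for all $\mu>0$. Rescaling each term gives
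$$\|T_\lambda\|\lesssim\sum_{j\ge0}2^{-j\Theta/2}\min\big(1,(2^{-j}\lambda)^{-\sigma'/2}\big)\lesssim\lambda^{-\Theta/2}.$$
The lower bound follows from Theorem D, since $\sigma\le1/d(S)\le\Theta$ by (4.6) and (4.7). ∎

## 7. Limits of the results

We first make an observation. If $q$ is a nondegenerate quadratic form on $\mathbb R^n$, some term in the expansion of its determinant is nonzero. So there is a permutation $\pi$ such that every monomial $x_ix_{\pi(i)}$ occurs in $q$. Averaging these exponents shows that $(2/n,\dots,2/n)$ lies in the Newton polyhedron of $q$, in every linear coordinate system.

**Theorems A and D need a logarithm.** For $S=x_1x_2t$, the observation and Corollary B give $h=1$. On the other hand,
$$W_r(\lambda)\gtrsim|\{x\in Q_r:|x_1x_2|\le1/\lambda\}|\gtrsim\lambda^{-1}\log\lambda .$$
So $\|T_\lambda\|\gtrsim\lambda^{-1/2}(\log\lambda)^{1/2}$ when $a(0)\ne0$. This example is known; see [Ta, Xu].

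**Theorem C needs a logarithm.** Let $P=\lambda x_2^2(t-x_1)^4$. Suppose that $p(t)=P(x,t)-P(x_0,t)$ has oscillation at most $1$ on $[t_0,t_0+\delta]$. Since $p$ has degree at most $4$, we have $|p'(t_0)|\lesssim\delta^{-1}$ and $|p^{(4)}|\lesssim\delta^{-4}$. For fixed $x_1$, these inequalities confine $x_2$ to a set of measure
$$\lesssim(\lambda\delta)^{-1/2}\max(\delta,|x_1-t_0|)^{-3/2}.$$
Integrating in $x_1$ and multiplying by $\delta$ gives $W(P)\lesssim\lambda^{-1/2}$.

Since $\int_{\mathbb R}e^{iu^4}du\ne0$, we have $|T_P1(x)|\gtrsim(\lambda x_2^2)^{-1/4}$ whenever $|x_1|\le\frac14$ and $\lambda x_2^2$ is large. Thus $\|T_P\|^2\gtrsim\lambda^{-1/2}\log\lambda$. The best power of the logarithm in Theorem C therefore lies between $1$ and $5/2$.

**The formula $\sigma=1/h$ fails for $n=3$.** Let $S=t\,q(x)^2$ with $q=x_1^2+x_2^2-x_3^2$, an operator version of a familiar scalar example. The Newton polyhedron of $q^2$ is twice that of $q$. By the observation and the proof of Corollary B, $h=\delta_{\rm mod}\le4/3$. However,
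$$W_r(\lambda)\gtrsim|\{x\in Q_r:|q(x)|\le\lambda^{-1/2}\}|\gtrsim\lambda^{-1/2}.$$
So $\sigma\le\frac12<\frac34\le1/h$. Neither the Newton height nor the modified Newton distance gives the exponent in dimension $3+1$, although formula (4.5) still does.
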